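\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\uH}{\underline{H}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}

\begin{document}

\title{Inequivalences between Soergel conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Soergel's conjecture can be stated for every reflection faithful representation of a Coxeter group in characteristic zero. We show that it is false in this generality, already over $\mathbb R$ and in rank three, the smallest possible rank. In affine type $A$, where the representations depend on a parameter $q$, we find the exact condition: the conjecture holds in all ranks if and only if $q$ is transcendental or has a positive real Galois conjugate.
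\end{abstract}

\maketitle

\section*{Introduction}

To a Coxeter system $(W,\mathcal S)$ and a reflection faithful (RF) representation $V$ over a field $k$, Soergel \cite{S} attached a category $\mathbf B_k(V)$ of graded bimodules whose split Grothendieck ring is the Hecke algebra. He conjectured that, at least over $\mathbb C$, the indecomposable objects give the Kazhdan--Lusztig basis. This is one statement for each $V$. The version for all real RF representations is Conjecture 2.7 of \cite{L}.

Libedinsky \cite{L} proved that the conjecture for $V$ is equivalent to the conjecture for any subrepresentation on which the simple reflections still act as reflections. In the diagrammatic setting it is now known that only the Cartan matrix, up to diagonal conjugation, matters (see \cite[Proposition 2.10]{EH}). Elias and Williamson \cite{EW} proved the conjecture for real representations with a positivity property. Riche \cite{R} reports that experts doubt it over other fields of characteristic zero. However, the failures that we know of in the literature occur in positive characteristic \cite{W}, or for Elias's deformation of affine type $A$ at a root of unity \cite{E}, which is not faithful. Away from roots of unity, Elias and Thomas \cite{ET} recently proved the conjecture for the spherical elements of this deformation.

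The strongest form of the theorem of \cite{L} would say that the conjectures for all RF representations of $W$ in characteristic zero are equivalent, and hence true. We disprove this. We then determine which parameters in affine type $A$ give, in every rank, a conjecture equivalent to the one for the geometric representation. They are exactly those that a field embedding brings within reach of the Elias--Williamson theorem. So in this family positivity is necessary as well as sufficient.

Section 1 fixes notation and recalls the results we use. Section 2 states the two main theorems. Section 3 contains the tools: a test for direct summands, proved over the field of fractions, and two lemmas on log-concave sequences. The theorems are proved in Section 4.

Two ideas come from earlier work. Computing an intersection form with Demazure operators is due to He and Williamson \cite{HW}. Encoding a word in Demazure operators inside a larger symmetric group is the method of Williamson \cite{W}, which we adapt so that the word closes up around the affine Coxeter graph. For a similar dependence on parameters in quiver Hecke algebras, see \cite{K}.

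\section{Definitions}

\subsection{}\label{basics}
All fields have characteristic zero. The Hecke algebra $\mathcal H$ of $(W,\mathcal S)$ has standard basis $H_w$ over $\mathbb Z[v,v^{-1}]$, with $H_s^2=1+(v^{-1}-v)H_s$. The Kazhdan--Lusztig element $\uH_w$ is the unique bar-invariant element of $H_w+\sum_y v\mathbb Z[v]H_y$.

\begin{defn}
A finite-dimensional representation $V$ of $W$ is \emph{RF} if it is faithful and the elements whose fixed space is a hyperplane are exactly the conjugates of elements of $\mathcal S$.
\end{defn}

Let $V$ be RF. Let $R=S(V^*)$, with $V^*$ in degree $2$, and let $Q$ be its field of fractions. Shifts are given by $M(j)_i=M_{i+j}$, and $\Hom$ and $\End$ of graded bimodules refer to maps of degree zero. For $s\in\mathcal S$ choose an equation $\alpha_s$ of the hyperplane of $s$, and put $\partial_s=\alpha_s^{-1}(1-s)$ and $B_s=R\otimes_{R^s}R(1)$. The category $\mathbf B_k(V)$ is generated by the $B_s$ under tensor products (written by juxtaposition), shifts, sums and summands. Write $R_w$ and $Q_w$ for $R$ and $Q$ with the right action twisted by $w$. We use the following results of \cite{S}; see also \cite[\S1]{R}.

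\begin{enumerate}
\item[(S1)] $\mathbf B_k(V)$ is Krull--Schmidt. There is a ring isomorphism $\ch$ from its split Grothendieck ring to $\mathcal H$ with $\ch B_s=\uH_s$ and $\ch R(1)=v$. The duality $\Hom^\bullet_{-R}(-,R)$ induces the bar involution.
\item[(S2)] The indecomposable objects are the shifts of self-dual bimodules $B_w$, $w\in W$. The bimodule $B_w\otimes_RQ$ is the sum of one copy of $Q_w$ and of copies of $Q_y$ with $y<w$. A product of $B_s$ with all $s$ in a parabolic subgroup only contains shifts of $B_w$ with $w$ in that subgroup.
\item[(S3)] (A case of the Hom formula.) If $\ch M=\sum a_w\uH_w$ with $a_w\in\mathbb N$, then $\dim\End(M)=\sum a_w^2$.
\end{enumerate}

\begin{conj}[Soergel]\label{cs}
For all $w\in W$ we have $\ch B_w=\uH_w$.
\end{conj}

If the conjecture holds for $V$, the multiplicity of $B_w$ in $M$ is determined by $\ch M$ in a way that does not depend on $V$. This is how we shall detect failure.

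The truth of the conjecture is unchanged by adding a trivial summand to $V$, as a special case of \cite{L}. It is also unchanged by extending $k$. Indeed, the action on $Q_w$ shows that the local algebra $\End(B_w)$ has residue field $k$, so $B_w$ stays indecomposable.

Let $V_0$ be Soergel's real RF representation. It has linearly independent roots, linearly independent coroots, and Cartan matrix $(-2\cos(\pi/m_{st}))$.

\begin{thm}[Elias--Williamson]\label{ew}
\leavevmode
\begin{enumerate}
\item Conjecture \ref{cs} holds for $V_0$ \cite[Theorem 1.1]{EW}.
\item More generally (see \cite[\S2]{R}), let $V$ be a real RF representation with linearly independent roots $\alpha_s$ and linearly independent coroots $\alpha_s^\vee$. Suppose that $w\alpha_s\in\sum_t\mathbb R_{\ge0}\alpha_t$ whenever $ws>w$, and that some $\rho\in V^*$ satisfies
\[
\langle w\rho,\alpha_s^\vee\rangle>0\iff sw>w\qquad(w\in W,\ s\in\mathcal S).
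\]
Then Conjecture \ref{cs} holds for $V$.
\end{enumerate}
\end{thm}

Our counterexamples use only part (1).

\subsection{}
Call $J\subset\mathcal S$ \emph{admissible} if $W_J$ is a finite Coxeter group with all components of type $A$. Let $w_J$ be its longest element and $\ell_J=\ell(w_J)$. Let $R^J$ be the ring of invariants, $\mu_J$ a product of equations of the $\ell_J$ reflecting hyperplanes, and
\[
\partial_J=\mu_J^{-1}\sum_{w\in W_J}(-1)^{\ell(w)}w\colon R\longrightarrow R^J .
\]
With the usual normalization of the roots, $\partial_J$ is the product of the $\partial_s$ along a reduced expression of $w_J$.

The following facts are classical (see for instance \cite{ESW}). The ring $R$ is free over $R^J$ and has dual bases for the form $\partial_J(fg)$. For $K\subset J$, the extension $R^J\subset R^K$ is Frobenius, with dual bases $e_i,e_i^*$ such that $\sum e_ie_i^*=\mu_J/\mu_K$. Finally, $B_J:=R\otimes_{R^J}R(\ell_J)$ is the indecomposable object $B_{w_J}$, its character is $\uH_{w_J}$, and $B_J\otimes_RQ\simeq\bigoplus_{w\in W_J}Q_w$.

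\section{Main theorems}

\subsection{}
Let $W$ be generated by $s,t,u$, with $m_{st}=2$ and $m_{su}=m_{tu}=\infty$. For $X,Y\in k$, let $V_{X,Y}$ be the representation whose dual has basis $\alpha_s,\alpha_t,\alpha_u$, with
\begin{gather*}
\partial_s\alpha_t=\partial_t\alpha_s=0,\qquad \partial_s\alpha_u=\partial_t\alpha_u=-1,\\
\partial_u\alpha_s=-X,\qquad\partial_u\alpha_t=-Y .
\end{gather*}
After rescaling the roots, $V_{4,4}$ is the geometric representation, which here equals $V_0$.

\begin{thm}\label{three}
Suppose that $\mathbb Q(X,Y)$ has a non-archimedean absolute value with $1<|X|<|Y|$. Then $V_{X,Y}$ is RF. If moreover $2(X-1)(Y-1)=\pm1$, then Conjecture \ref{cs} fails for $V_{X,Y}$.

In particular, it fails over $\mathbb R$ and over $\mathbb C$ for $X=1+2^{-1/3}$ and $Y=1+2^{-2/3}$.
\end{thm}

The rank is optimal, since the conjecture holds for every RF representation of a dihedral group \cite[\S4]{S}.

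\subsection{}
For $n\ge3$, the Coxeter group of type $\widetilde A_{n-1}$ is generated by the adjacent transpositions of $S_n$ and one more reflection $u'$. For $q\in k^\times$, let $V_{n,q}$ be the representation whose dual has basis $z_1,\dots,z_n$, where $S_n$ permutes the $z_i$, and $u'$ exchanges $z_n$ with $qz_1$ and fixes the other $z_i$. This is the deformation introduced in \cite{E}, whose parameter is a square root of ours.

If we put $z_{i+n}=qz_i$, an affine permutation $w$ acts by $z_i\mapsto z_{w(i)}$. Its matrix is monomial, and the nonzero entries are powers of $q$ whose exponents add up to zero. Suppose $q$ is not a root of unity. Then the action is faithful, and $w-1$ has rank one only when $w$ exchanges some $z_i$ and $z_j$ and fixes the remaining basis vectors. So $V_{n,q}$ is RF.

\begin{thm}\label{affine}
Suppose $q\in k^\times$ is not a root of unity. The following are equivalent.
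\begin{enumerate}
\item Conjecture \ref{cs} holds for $V_{n,q}$ for every $n\ge3$.
\item It holds for $V_{n,q}$ for infinitely many $n$.
\item Either $q$ is transcendental, or its minimal polynomial over $\mathbb Q$ has a positive real root.
\end{enumerate}
For $k=\mathbb Q$ and $q=-1/2$, the conjecture fails for all $n\ge11$.
\end{thm}

\begin{rem}
Up to trivial summands, these $V_{n,q}$ and $V_0$ are all the RF representations in type $\widetilde A_{n-1}$. Indeed, after rescaling the roots, any such $V$ has the Cartan matrix of some $V_{n,q}$, whose determinant is $2-q-q^{-1}$. If $q\ne1$, then $V$ is the sum of $V_{n,q}$ and a trivial representation, and faithfulness excludes roots of unity. If $q=1$, the roots are independent and so are the coroots, since otherwise a nonzero translation would fix a hyperplane pointwise.
\end{rem}

\begin{rem}
Theorem \ref{affine} is a statement about all large ranks. We do not determine the set of bad parameters for a fixed $n$, and we do not claim that $11$ is minimal.
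\end{rem}

\section{Work over the field of fractions and in the coinvariant algebra}

\subsection{}
For $M\in\mathbf B_k(V)$, let $M^w$ be the $Q_w$-isotypic part of $M\otimes_RQ$. Since $V$ is faithful, there are no nonzero maps between distinct $Q_w$, and $M\mapsto M^w$ is a functor.

\begin{prop}\label{test}
Let $V$ be RF, let $P,J_1,\dots,J_r$ be admissible, and put $K_i=J_i\cap P$. Assume:
\begin{enumerate}
\item[(a)] whenever $w_P=g_1\cdots g_r$ with $g_i\in W_{J_i}$, every $g_i$ lies in $W_{K_i}$;
\item[(b)] the integer $D=\sum_i(\ell_{J_i}-\ell_{K_i})$ equals $\sum_i\ell_{K_i}-\ell_P$.
\end{enumerate}
Then the operator
\[
\Theta=\frac{\mu_{J_1}}{\mu_{K_1}}\,\partial_{K_1}\cdots\frac{\mu_{J_r}}{\mu_{K_r}}\,\partial_{K_r}
\]
on $R$ equals $\kappa\,\partial_P$ for some $\kappa\in k$. Moreover, $B_P$ is a direct summand of $B_{J_1}\cdots B_{J_r}$ if and only if $\kappa\ne0$.
\end{prop}

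\begin{proof}
Put $w=w_P$, $B=B_{J_1}\cdots B_{J_r}$ and
\[
B'=B_{K_1}\cdots B_{K_r}=R\otimes_{R^{K_1}}R\otimes\cdots\otimes_{R^{K_r}}R\,(\ell_P+D).
\]
The map $f\otimes g\mapsto f\partial_Pg$ identifies $B_P$ with the bimodule of all $R^P$-linear operators on $R$, shifted by $-\ell_P$. By (b), $\Theta$ has the same degree as $\partial_P$, which spans the lowest degree. So $\Theta=\kappa\partial_P$.

Consider the maps of degree zero
\[
B_P\xrightarrow{\ \iota_0\ }B'(-D)\xrightarrow{\ \eta\ }B\xrightarrow{\ \epsilon\ }B'(D)\xrightarrow{\ \pi_0\ }B_P .
\]
Here $\iota_0(f\otimes g)=f\otimes1\otimes\cdots\otimes1\otimes g$ and
\[
\pi_0(f_0\otimes\cdots\otimes f_r)=f_0\partial_{K_1}f_1\cdots\partial_{K_r}f_r .
\]
The map $\epsilon$ is the natural surjection. On the $i$th factor, $\eta$ is $f\otimes g\mapsto\sum_j fe_j\otimes e_j^*g$, for dual bases of $R^{K_i}$ over $R^{J_i}$. Thus $\epsilon\eta$ multiplies the $i$th factor by $\mu_{J_i}/\mu_{K_i}$, and in particular $\eta$ is injective. Put $\iota=\eta\iota_0$ and $\pi=\pi_0\epsilon$. Then $\pi\iota(1\otimes1)=\Theta$, so $\pi\iota=\kappa\cdot\mathrm{id}$. Hence $B_P$ is a summand if $\kappa\neq0$.

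Conversely, suppose $\pi'\iota'=\mathrm{id}$ for some $\iota'\colon B_P\to B$ and $\pi'\colon B\to B_P$. The dimension of $B^w$ is the number of factorizations $w=g_1\cdots g_r$ with $g_i\in W_{J_i}$, and similarly for $(B')^w$. So a factorization $(g_i)$ exists, and by (a) the surjection $\epsilon^w$ is bijective.

We first check that $\pi^w$ and $\iota^w$ are nonzero. Each $g_i$ is an $R^{K_i}$-linear operator, so it lies in $R\partial_{K_i}R$. Hence the image of $\pi$ contains the operator $w$, which generates a copy of $R_w$. So $\pi^w\ne0$. Next, the map
\[
B'\to R_w,\qquad f_0\otimes\cdots\otimes f_r\mapsto f_0\,g_1(f_1)\,g_1g_2(f_2)\cdots w(f_r),
\]
is nonzero on the image of $\iota_0$. Since $\eta$ is injective, $\iota^w\ne0$.

Now we claim that the maps $\psi^w$, for $\psi\in\Hom(B,B_P)$, form a $k$-vector space of dimension at most one. The map $\phi\colon B_P\to R_w(\ell_P)$ given by $f\otimes g\mapsto fw(g)$ is an isomorphism on $w$-parts. Since $(\ker\epsilon)^w=0$ and $R_w$ is torsion-free, $\phi\psi$ factors through $\epsilon$. It is therefore enough to show that
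\begin{equation}\label{onedim}
\dim\Hom(B'(D),R_w(\ell_P))\le1 .
\end{equation}
By (S2), the summands of $B'$ other than the $B_P(j)$ have no nonzero map to $R_w$. The lowest degree of $B'$ is $-\ell_P-D$, and this component has dimension one. So $B_P(j)$ can occur only for $j\le D$, and at most once for $j=D$. As $B'$ is self-dual, $B_P(j)$ can occur only for $j\ge-D$, and at most once for $j=-D$. The bimodule $B_P(j+D)$ is generated by one element of degree $-\ell_P-j-D$. Its space of maps to $R_w(\ell_P)$ is therefore zero for $j>-D$ and a line for $j=-D$. This proves \eqref{onedim}.

Since $B$ and $B_P$ are self-dual, the claim also holds for $\Hom(B_P,B)$. Hence $(\pi')^w\in k\pi^w$ and $(\iota')^w\in k\iota^w$. So $\mathrm{id}=(\pi'\iota')^w$ is a multiple of $\kappa\cdot\mathrm{id}$, and $\kappa\ne0$.
\end{proof}

\subsection{}
Let $C_m$ be the quotient of $\mathbb Q[x_1,\dots,x_m]$ by the ideal generated by the symmetric polynomials of positive degree. Let $\partial_i$ be the Demazure operator for $x_i-x_{i+1}$, and put $\xi_i=x_1^{m-1-i}\in C_m$.

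\begin{defn}
A \emph{balanced word} is a word $T$ in the operators $x_1,\partial_1,\dots,\partial_{m-1}$ containing as many letters $x_1$ as Demazure operators. It \emph{realizes} the sequence $(c_0,\dots,c_d)$, where $1\le d<m$, if $T\xi_i=c_i\xi_i$ in $C_m$ for $0\le i\le d$.
\end{defn}

A sequence of positive numbers is \emph{strictly log-concave} if its ratios $c_i/c_{i-1}$ are strictly decreasing. The next lemma is analogous to Huh's realization of log-concave sequences as multidegrees \cite[Theorem 21]{Hu}.

\begin{lem}\label{realize}
Let $(c_0,\dots,c_d)$ be a strictly log-concave sequence of positive rational numbers. For large $m$, some positive multiple of it is realized by a balanced word containing $\partial_1$.
\end{lem}

\begin{proof}
Put $N=m-2$, and let $h_r=\partial_1(x_1^{r+1})$ be the complete symmetric polynomial in $x_1,x_2$. On polynomials symmetric in $x_1,x_2$, the operator $\partial_1x_1^{r+1}$ is multiplication by $h_r$. For $0\le r\le N/2$ put
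\[
\Lambda_r=\partial_{m-1}\cdots\partial_2\,(\partial_1x_1^{r+1})(\partial_1x_1^{N-r+1})\,\partial_1 .
\]
We claim that for $0\le i\le N$,
\begin{equation}\label{Lambda}
\Lambda_r\xi_i=\bigl(1+\min(r,i,N-i)\bigr)\,\xi_{i+1}.
\end{equation}
The left side is $\partial_{m-1}\cdots\partial_2(h_rh_{N-r}h_{N-i})$. It is symmetric in $x_2,\dots,x_m$, so by degree it is a multiple of $\xi_{i+1}$. To find the coefficient, multiply by $x_1^{i+1}$ and apply $\partial_{m-1}\cdots\partial_1$. By the braid relations the result is
\[
(\partial_{m-2}\cdots\partial_1)(\partial_{m-1}\cdots\partial_2)(h_ih_{N-i}\,h_rh_{N-r}),
\]
an intersection number on the Grassmannian $\mathrm{Gr}(2,m)$. By Pieri's rule, $h_ih_{N-i}$ is the sum of the Schubert classes of shape $(N-j,j)$ for $0\le j\le\min(i,N-i)$. These classes are orthonormal, which gives \eqref{Lambda}.

Consequently, if $p+d\le N$, the balanced word $x_1^{p+1}\Lambda_r\Lambda_0^p$ realizes $\bigl(1+\min(r,p+i,N-p-i)\bigr)_i$. Take $N$ large, and either $r=p+j$ or $p=N-r$. We obtain the sequences
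\[
\bigl(b+\min(i,j)\bigr)_i\quad(b\ge1,\ 1\le j\le d),\qquad\qquad (b-i)_i\quad(b>d).
\]
Concatenating words realizes any termwise product of them.

Let $\alpha>\beta>0$ be integers and let $e$ be a large integer. The following products telescope.
\begin{enumerate}
\item[(i)] The product of the sequences $(b-i)_i$ over $e\beta<b\le e\alpha$ has $i$th ratio $(e\beta+1-i)/(e\alpha+1-i)$. This tends to $\beta/\alpha$ as $e\to\infty$.
\item[(ii)] For fixed $j$, the product of the sequences $(b+\min(i,j))_i$ over $e\beta<b+j\le e\alpha$ has $i$th ratio $(e\alpha-j+i)/(e\beta-j+i)$ for $i\le j$, and $1$ for $i>j$. This is exactly $\alpha/\beta$ for $i=j$, and tends to $\alpha/\beta$ for $i<j$.
\end{enumerate}
Divide $(c_i)$ by a product (i) with $\beta/\alpha<c_d/c_{d-1}$ and $e$ large. The ratios $\rho_i$ of the quotient then satisfy
\[
\rho_1>\dots>\rho_j>1,\qquad\rho_i=1\ \text{ for } j<i\le d,
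\]
with $j=d$. Whenever this condition holds for some $j\ge1$, dividing by a product (ii) with $\alpha/\beta=\rho_j$ and $e$ large gives the same condition for $j-1$. After $d$ such steps the sequence is constant.
\end{proof}

The last lemma is a known refinement of P\'olya's theorem on positive polynomials (compare \cite{Ha}). We include a proof.

\begin{lem}\label{polya}
Let $F\in\mathbb Q[Z]$ be monic of degree $e$, with no root in $[0,\infty)$. For large $d$, the coefficients $c_0,\dots,c_d$ of $(1+Z)^{d-e}F$ are positive and strictly log-concave.
\end{lem}

\begin{proof}
Write $F=\sum f_jZ^j$, and let $(y)_j$ denote the falling factorial. Then $c_i=\binom di G_d(i/d)$, where
\[
G_d(\tau)=\sum_jf_j\frac{(d\tau)_j\,(d-d\tau)_{e-j}}{(d)_e}.
\]
The polynomials $G_d$ have degree at most $e$. They converge coefficientwise to $\sum f_j\tau^j(1-\tau)^{e-j}$, which is positive on $[0,1]$. So for large $d$ all $c_i$ are positive, and the second differences of $\log G_d(i/d)$ are $O(d^{-2})$ uniformly in $i$. The second differences of $\log\binom di$ are at most $-\log(1+1/d)$, and they dominate.
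\end{proof}

\section{Proofs of the theorems}

\subsection{Proof of Theorem \ref{three}}
The numerical example satisfies the hypotheses for the $2$-adic absolute value, since $|X|=2^{1/3}$ and $|Y|=2^{2/3}$. It remains to prove the two general assertions.

\begin{lem}
If $1<|X|<|Y|$, then $V_{X,Y}$ is RF.
\end{lem}

\begin{proof}
We may take $k=\mathbb Q(X,Y)$. On a vector $b\alpha_s+c\alpha_t+a\alpha_u$, each generator changes one coordinate:
\[
s\colon b\mapsto a-b,\qquad t\colon c\mapsto a-c,\qquad u\colon a\mapsto Xb+Yc-a .
\]
Let $\Omega$ be the set of vectors with $a\ne0$ and $|a|\ge\max(|Xb|,|Yc|)$. It contains $\alpha_u$. Apply $g\in\{s,t,st\}$ to a vector of $\Omega$. Each modified coordinate acquires absolute value $|a|$. Afterwards $|Xb|\ne|Yc|$, and the larger of the two exceeds $|a|$. Hence $ug$ maps $\Omega$ into itself and strictly increases $|a|$.

Every element of $W=\langle s,t\rangle*\langle u\rangle$ is conjugate to one of $1,s,t,st,u$, or to a nonempty product of such elements $ug$. These products act with infinite order. So the representation is faithful, and every involution is conjugate to $s$, $t$, $st$ or $u$.

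There is an invariant symmetric form on $V_{X,Y}^*$ for which $\alpha_s,\alpha_t,\alpha_u$ have squares $2X,2Y,2$. Its determinant is $2XY(4-X-Y)\ne0$. An isometry of a nondegenerate symmetric form whose fixed space is a hyperplane is an involution. Since the fixed space of $st$ has codimension two, the lemma follows.
\end{proof}

Now let $V_{X,Y}$ be any RF member of the family. Put $A=R^{\{s,t\}}$, $\partial=\partial_s\partial_t$ and $\delta=-2(X-1)(Y-1)$. Let $U$ be $R\otimes_{R^u}R(3)$, viewed as a graded $A$-bimodule. Tensor powers below are taken over $A$.

\begin{lem}\label{circle}
We have $U\simeq A(1)\oplus A(-1)\oplus E$, where $E$ carries maps $\ev\colon E^{\otimes2}\to A$ and $\coev\colon A\to E^{\otimes2}$ of degree zero that satisfy the zigzag identities and $\ev\circ\coev=\delta$.
\end{lem}

\begin{proof}
Let $e_i,e_i^*$ be dual bases of $R$ over $A$, and let $f_j,f_j^*$ be dual bases of $R$ over $R^u$. On $U$ define
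\begin{align*}
\ev\bigl((f\otimes g)\otimes(g'\otimes f')\bigr)&=\partial\bigl(f\,\partial_u(gg')\,f'\bigr),\\
\coev(1)&=\sum_{i,j}(f_j\otimes e_i)\otimes(e_i^*\otimes f_j^*).
\end{align*}
The zigzag identities follow from the definition of dual bases. We have $\partial(\alpha_s\alpha_u)=\partial(\alpha_t\alpha_u)=-2$ and $\partial(\alpha_u^2)=2$. So on $U$,
\begin{align*}
\ev\circ\coev=\partial\bigl(\alpha_u\partial_u(\alpha_s\alpha_t)\bigr)
&=\partial\bigl(\alpha_s\alpha_t-(\alpha_s+X\alpha_u)(\alpha_t+Y\alpha_u)\bigr)\\
&=2X+2Y-2XY .
\end{align*}

Let $\theta=\sum f_j\otimes f_j^*$, which commutes with $R$, and let $\epsilon\colon U\to R$ be multiplication. For $g\in R$ and $y\in U$,
\begin{equation}\label{sym}
\ev(g\theta\otimes y)=\partial(g\,\epsilon(y))=\ev(y\otimes g\theta).
\end{equation}
Put $L=A\theta\oplus A\alpha_s\theta\simeq A(1)\oplus A(-1)$. Since $\epsilon(\theta)=\alpha_u$ and $\alpha_s^2\in A$, the Gram matrix of $\ev$ on $L$ is $\left(\begin{smallmatrix}0&-2\\-2&0\end{smallmatrix}\right)$. By \eqref{sym}, the left and right orthogonals of $L$ are the same sub-bimodule $E$, and $U=L\oplus E$.

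As $\ev$ is block diagonal, the diagonal components of $\coev$ satisfy the zigzag identities on $L$ and on $E$. The Gram matrix on $L$ is symmetric of size two, so $L$ contributes $2$ to $\ev\circ\coev$. What remains for $E$ is $2X+2Y-2XY-2=\delta$.
\end{proof}

For a graded $A$-bimodule $M$, put $\Ind M=R\otimes_AM\otimes_AR(2)$. This functor is faithful. We have $\Ind A=B_sB_t=B_{st}$ and $\Ind U^{\otimes j}=B_{st}(B_uB_{st})^j$. So $\mathcal E_j=\Ind E^{\otimes j}$ is a Soergel bimodule.

Put $b=\uH_{st}$ and $[2]=v+v^{-1}$, so that $b^2=[2]^2b$. Lemma \ref{circle} gives $\ch\mathcal E_1=b\uH_ub-[2]b$. Since $R$ is free over $A$, we have $\ch\mathcal E_j=(\ch\mathcal E_1)^j/[2]^{2j-2}$. These characters are bar-invariant and independent of $X$ and $Y$.

For $y$ beginning and ending with $u$, put
\[
G_y=bH_yb=\sum_{g,g'\in\langle s,t\rangle}v^{4-\ell(g)-\ell(g')}H_{gyg'} .
\]
Then $\ch\mathcal E_1=G_u+v^2[2]b$. Expanding $b=H_{st}+vH_s+vH_t+v^2$ in the middle of $bH_ubH_ub$, we get
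\[
\ch\mathcal E_2=G_{ustu}+v(G_{usu}+G_{utu})+(3v+v^3)G_u+(1+v^2)^3b .
\]
Thus $\ch\mathcal E_2-b$ has the defining properties of $\uH_{stustust}$. By (S3), $\dim\End(\mathcal E_2)=2$, and hence $\dim\End(E^{\otimes2})\le2$.

Assume $\delta\ne0$. The map $\coev\circ\ev$ is nonzero and factors through $A$, while $E^{\otimes2}$ has rank $36$. So this map and the identity form a basis of $\End(E^{\otimes2})$. By adjunction, the two crossingless matchings of four points give bases of $\Hom(A,E^{\otimes4})$ and of $\Hom(E^{\otimes4},A)$. The composition pairing between these spaces is the Temperley--Lieb Gram matrix
\begin{equation}\label{gram}
\begin{pmatrix}\delta^2&\delta\\ \delta&\delta^2\end{pmatrix}.
\end{equation}
Its rank is the multiplicity of $A$ as a summand of $E^{\otimes4}$.

This rank is also the multiplicity of $B_{st}$ in $\mathcal E_4$. Indeed, let $a_j$ be the multiplicity of $A(j)$ in $E^{\otimes4}$, and $a_j'$ that of $B_{st}(j)$ in $\mathcal E_4$. Clearly $a_j\le a_j'$. As an $A$-bimodule, $\Ind M$ is a sum of $16$ shifts of $M$. Restricting $\mathcal E_4$ and applying Krull--Schmidt gives $16\sum a_j\ge16\sum a_j'$. So $a_j=a_j'$ for all $j$.

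For $V_0=V_{4,4}$ we have $\delta=-18$, and \eqref{gram} has rank two. For $\delta=\pm1$ it has rank one. The character of $\mathcal E_4$ is the same in both cases, and the conjecture holds for $V_0$. So it fails when $\delta=\pm1$. \qed

\subsection{Proof of Theorem \ref{affine}}
The main step is the following.

\begin{prop}\label{main}
Let $T$ be a balanced word with $a$ letters $x_1$ that realizes a sequence $(c_0,\dots,c_d)$ of positive numbers in $C_m$. Put $n=m+d+a+1$. If $q$ is not a root of unity and $\sum c_iq^i=0$, then Conjecture \ref{cs} fails for $V_{n,q}$.
\end{prop}

\begin{proof}
We treat $V_{n,q}$ and $V_0$ together, putting $q=1$ for $V_0$. In both cases there are linear forms $z_1,\dots,z_n$, permuted by $S_n$, such that the simple roots are the $z_i-z_{i+1}$ and $z_n-qz_1+\zeta$, with $\zeta$ invariant. For $V_{n,q}$ we have $\zeta=0$, and for $V_0$ the form $\zeta$ is the sum of the simple roots.

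Put $l=d+a+1$ and rename
\[
(z_1,\dots,z_n)=(y_l,\dots,y_1,x_1,\dots,x_m).
\]
The simple reflections of $S_n$ are $s_i=(x_i\ x_{i+1})$, $t_j=(y_j\ y_{j+1})$ and $u=(x_1\ y_1)$. We use the roots $x_i-x_{i+1}$, $y_j-y_{j+1}$ and $x_1-y_1$. Put
\[
P=\mathcal S\setminus\{u,u'\},\quad J'=\{u,t_1,\dots,t_{d-1}\},\quad J''=\{u',s_2,\dots,s_{m-1}\},
\]
and $K'=J'\cap P$, $K''=J''\cap P$. Thus $W_P=S_m\times S_l$. Let $\widehat T$ be obtained from $T$ by replacing each $\partial_i$ by $s_i$, and the $j$th letter $x_1$ from the left by the string $t_{d+j},\dots,t_2,t_1,u$. We apply Proposition \ref{test} to the sequence
\begin{equation}\label{seq}
s_{m-1},\dots,s_1,\ \ t_1,\dots,t_d,\ \ J',\ \ \widehat T,\ \ J'',\ \ s_1,\dots,s_{m-1},\ \ t_{l-1},\dots,t_{a+1},
\end{equation}
in which a letter stands for a one-element subset. Write $\sigma_j=t_{d+j}\cdots t_1$. This element sends $y_1$ to $y_{d+j+1}$, and $y_{i+1}$ to $y_i$ for $1\le i\le d+j$.

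\medskip\noindent\emph{Condition} (b).
The subsets $J'$ and $J''$ contribute $d$ and $m-1$ to $D$, and each letter $u$ contributes $1$. So $D=d+a+m-1$. In $\sum\ell_{K_i}$, the generators $s_i$ contribute
\[
(m-1)+a+\tbinom{m-1}2+(m-1)=\tbinom m2+a+m-1,
\]
and the generators $t_j$ contribute
\[
d+\tbinom d2+\sum_{j=1}^a(d+j)+d=\tbinom l2+d .
\]
The total is $\ell_P+D$, as required.

\medskip\noindent\emph{Condition} (a).
Take a factorization of $w_P$ along \eqref{seq}. The generator $u'$ occurs only in $J''$, so the corresponding factor lies in $W_{J''}\cap S_n=W_{K''}$. Group the factors as
\[
w_P=h_0\,\gamma_1h_1\,\gamma_2h_2\cdots\gamma_ah_a,
\]
where $\gamma_j$ is the product of a subword of $t_{d+j}\cdots t_1u$. Then $h_0$ fixes $y_{d+2},\dots,y_l$, the elements $h_1,\dots,h_{a-1}$ fix every $y_i$, and $h_a$ fixes $y_1,\dots,y_a$.

We show by descending induction that $\gamma_j=\sigma_j$, with the letter $u$ omitted. If this holds for all larger indices, then $h_j\gamma_{j+1}\cdots\gamma_ah_a$ sends $y_{a-j+1}$ to $y_1$. On the other hand $w_P$ sends $y_{a-j+1}$ to $y_{d+j+1}$, which is fixed by $h_0\gamma_1\cdots h_{j-1}$. So $\gamma_j(y_1)=y_{d+j+1}$. This forces the subword to omit $u$ and to use every other letter.

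Now all factors except possibly the one in $W_{J'}$ lie in $W_P$. Hence that one does too, and (a) holds.

\medskip\noindent\emph{Computation of $\kappa$.}
Put $\Delta_x=\partial_{s_{m-1}}\cdots\partial_{s_1}$, $\Delta_y=\partial_{t_1}\cdots\partial_{t_d}$, $\partial_{\sigma_j}=\partial_{t_{d+j}}\cdots\partial_{t_1}$, and
\[
f=\prod_{j=1}^d(x_1-y_j),\qquad g(y)=\prod_{i=2}^m(qy-x_i-\zeta).
\]
We may normalize so that $\mu_{J'}/\mu_{K'}=f$ and $\mu_{J''}/\mu_{K''}=g(y_l)$. Then
\[
\Theta=\Delta_x\Delta_y\,f\,\partial_{K'}\,\widetilde T\,g(y_l)\,\partial_{K''}\,
\partial_{s_1}\cdots\partial_{s_{m-1}}\,\partial_{t_{l-1}}\cdots\partial_{t_{a+1}},
\]
where $\widetilde T$ is $T$ with its $j$th letter $x_1$ replaced by the operator $\partial_{\sigma_j}\circ(x_1-y_1)$.

The braid relations give $\partial_{t_i}\partial_{\sigma_j}=\partial_{\sigma_j}\partial_{t_{i+1}}$ for $1\le i<d+j$, and $\partial_{t_{i+1}}$ commutes with $x_1-y_1$. So $\partial_{t_i}\widetilde T=\widetilde T\partial_{t_{i+a}}$ for $1\le i\le d$. Moving $\partial_{K'}$ through $\widetilde T$ turns it into $\partial_{\{t_{a+1},\dots,t_{l-2}\}}$, which commutes with $g(y_l)$. Therefore
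\[
\Theta=\Delta_x\Delta_y\,f\,\widetilde T\,g(y_l)\,\partial_{I'},
\]
where
\[
I'=\{s_1,\dots,s_{m-1},t_{a+1},\dots,t_{l-1}\}.
\]
We also put $I=\{s_1,\dots,s_{m-1},t_1,\dots,t_d\}=w_PI'w_P$.

Regard operators as $Q$-linear combinations of elements of $W_P$, and consider the coefficient of $w_P$. Move all the operators $\partial_{\sigma_j}$ to the right, up to $\partial_{I'}$, using the rule $\partial_t\circ h=t(h)\partial_t+\partial_t(h)$ for $h\in R$. Together they consist of $\sum_j(d+j)=\ell_P-\ell_I$ simple Demazure operators. A term in which one of these is lost is supported on double cosets $W_I\gamma W_{I'}$ with $\ell(\gamma)<\ell_P-\ell_I$. Such a term does not involve $w_P$, because every element of $W_Iw_PW_{I'}=W_Iw_P$ has length at least $\ell_P-\ell_I$.

The product $\sigma_1\cdots\sigma_j$ sends $y_1$ to $y_{d+j+1}$, and $\sigma_1\cdots\sigma_a$ sends $y_l$ to $y_{d+1}$. So the one remaining term is
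\[
\Delta_x\Delta_y\,f\,T'\,g(y_{d+1})\,\partial_{\sigma_1}\cdots\partial_{\sigma_a}\partial_{I'},
\]
where $T'$ is $T$ with its $j$th letter $x_1$ replaced by $x_1-y_{d+j+1}$. We have
\[
\partial_{\sigma_1}\cdots\partial_{\sigma_a}\partial_{I'}=\partial_I\partial_{\sigma_1}\cdots\partial_{\sigma_a}=\partial_P,
\]
and $\Phi\partial_P=\Phi(1)\partial_P$ for every $R^P$-linear operator $\Phi$. Comparing coefficients of $w_P$ gives
\[
\kappa=\Delta_x\Delta_y\bigl(f\cdot T'(g(y_{d+1}))\bigr).
\]

This is a scalar, and all the operators in it are $R^I$-linear. We may therefore compute it modulo the ideal generated by the elements of $R^I$ of positive degree. That ideal contains $\zeta$ and $y_{d+2},\dots,y_l$, so $T'$ becomes $T$. Put $y=y_{d+1}$. The elementary symmetric polynomials satisfy $e_i(y_1,\dots,y_d)\equiv(-y)^i$ and $e_i(x_2,\dots,x_m)\equiv(-x_1)^i$. Hence
\[
f\equiv\sum_{i=0}^dx_1^iy^{d-i},\qquad g(y)\equiv\sum_{i=0}^{m-1}(qy)^i\,\xi_i .
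\]
Moreover $\Delta_y(y^i)$ is congruent to $(-1)^d$ for $i=d$ and to $0$ otherwise, and $\Delta_x(x_1^{m-1})=1$. Thus
\[
\kappa=(-1)^d\sum_{i=0}^dq^i\,\Delta_x(x_1^i\,T\xi_i)=(-1)^d\sum_{i=0}^dc_iq^i .
\]

For $V_0$ this is $\pm\sum c_i\neq0$, and for $V_{n,q}$ it is zero. By Proposition \ref{test}, $B_P$ is a summand of the product associated with \eqref{seq} for $V_0$, but not for $V_{n,q}$. The product has the same character in both cases, and the conjecture holds for $V_0$. So it fails for $V_{n,q}$.
\end{proof}

We can now prove the theorem. The implication (1)$\Rightarrow$(2) is trivial.

\medskip\noindent(2)$\Rightarrow$(3).
Suppose that (3) fails. Then $q$ is algebraic and its minimal polynomial has no root in $[0,\infty)$. By Lemma \ref{polya}, $q$ is a root of a rational polynomial whose coefficients are positive and strictly log-concave. By Lemma \ref{realize}, a positive multiple of this sequence is realized by a balanced word $T$ containing $\partial_1$. Proposition \ref{main} gives an $n$ for which the conjecture fails.

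Since $\partial_1x_1\partial_1=\partial_1$, we can increase $a$ by one without changing the operator $T$. So the conjecture also fails for every larger $n$, and (2) fails.

\medskip\noindent(3)$\Rightarrow$(1).
By (3), the field $\mathbb Q(q)$ embeds in $\mathbb R$ with $q$ positive. By \S\ref{basics} we may assume that $k=\mathbb R$, $q>0$ and $q\ne1$. Let $e_1,\dots,e_n$ be the basis dual to the $z_i$, and put $e_{i+n}=q^{-1}e_i$, so that $we_i=e_{w(i)}$. For $1\le i\le n$ take the root $z_i-z_{i+1}$ and the coroot $e_i-e_{i+1}$, and let $s$ be the corresponding simple reflection. Both families are linearly independent, because $q\neq1$.

If $ws>w$, then $w(i)<w(i+1)$, and $w\alpha_s=z_{w(i)}-z_{w(i+1)}$ is a nonnegative combination of simple roots. Define $\rho$ by $\rho(e_j)=\pm q^{-j/n}$ for all $j\in\mathbb Z$, with the sign that makes this sequence strictly decreasing. Then
\[
\langle w\rho,\alpha_s^\vee\rangle=\rho(e_{w^{-1}(i)})-\rho(e_{w^{-1}(i+1)})
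\]
is positive exactly when $w^{-1}(i)<w^{-1}(i+1)$, that is, when $sw>w$. So Theorem \ref{ew}(2) applies.

\medskip
Finally, take $m=4$, $d=1$ and
\[
T=x_1\Lambda_1=x_1\,\partial_3\partial_2\,\partial_1x_1^2\,\partial_1x_1^2\,\partial_1 .
\]
By \eqref{Lambda} this word realizes $(1,2)$, and it has $a=5$. So the conjecture fails when $1+2q=0$ and $n=11$. As above, it then fails for all $n\ge11$. \qed

\end{document}
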